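\documentclass[a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage{fullpage}

\newcommand{\BC}{{\mathbb C}}\newcommand{\BE}{{\mathbb E}}\newcommand{\BF}{{\mathbb F}}
\newcommand{\BQ}{{\mathbb Q}}\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CP}{{\mathcal P}}\newcommand{\fX}{{\mathfrak X}}\newcommand{\bx}{{\mathbf x}}
\newcommand{\Sel}{{\mathrm{Sel}}}\newcommand{\Fil}{{\mathrm{Fil}}}\newcommand{\ord}{{\mathrm{ord}}}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\s}{\medskip\noindent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Selmer groups of the quartic twists $y^2=x^3-Dx$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The elliptic curves over $\BQ$ of $j$-invariant $1728$ are the quartic twists $E_D:y^2=x^3-Dx$.
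We determine the distribution of their $2^\infty$-Selmer groups in natural density,
jointly with those of the $2$-isogenous curves $E_{-4D}$.
The family splits into classes, and the law on a class depends only on an integer $u$.
Along the chain of $2$-isogenies, the Cassels--Tate pairings behave in turn like two random alternating matrices
and like one random rectangular matrix.

The law differs from the one in the Bhargava--Kane--Lenstra--Poonen--Rains model.
For $u=0,-2,2$ the analytic Sha is odd with density $\delta=0.288\cdots$, $\frac43\delta$ and $0$,
the three constants found by Feng, Liu, Pan and Tian for tiling number curves.
The proof writes every higher descent in terms of one matrix of Fox derivatives and estimates its Fourier coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

An elliptic curve over $\BQ$ has $j$-invariant $1728$ exactly when it is isomorphic to
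$$E_D:\ y^2=x^3-Dx$$
for a fourth-power-free integer $D$. These are the curves on which Birch and Swinnerton-Dyer tested their conjecture \cite{BSD}.
The congruent number curves form the thin subfamily in which $D$ is a square.
Each $E_D$ has a $2$-isogeny $\phi:E_D\to E_{-4D}$. We also write $\phi$ for the dual isogeny, so that $\phi^2=2$.

Much is known about Selmer groups of \emph{quadratic} twists.
Building on the $2$-Selmer statistics begun by Heath-Brown \cite{HB}, Smith \cite{Sm1,Sm2} proved that for most curves
the $2^\infty$-Selmer groups follow the model of \cite{BKLPR}. He also found the distribution of coranks for every curve \cite{Sm3}.
Feng, Liu, Pan and Tian \cite{FLPT} showed that the tiling number curves $ny^2=x(x-1)(x+3)$ depart from that model.
On their classes of sign $+1$, the $2$-Selmer group modulo torsion vanishes with limit density
$$\delta:=\prod_{i\ge1}(1-2^{-i})=0.288788\cdots,\qquad \tfrac43\delta,\qquad\text{or}\qquad 0 .$$
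Pan and Tian \cite{PT} went on to treat the $2$-Selmer ranks in all families with full rational $2$-torsion.

These theorems do not apply to the \emph{quartic} twists $E_D$, because the twisting automorphism is not defined over $\BQ$ and $E_D[2]$ varies with $D$.
The closest earlier results are the distribution of the $\phi$-Selmer groups of $E_D$, due to Kane and Thorne \cite{KT},
and that of $3$-Selmer ranks of cubic twists, due to Koymans and Smith \cite{KS}.
For analytic work on quartic twists over $\BQ$ and $\BQ(i)$, see \cite{DDFW,CFD}.
In this paper we determine the distribution of the whole $2^\infty$-Selmer group.

Write $D=dn$, where $n$ is the product of the odd primes dividing $D$ exactly once, and let $\Sigma_0$ be the set of places dividing $2d\infty$.
Two integers are \emph{equivalent} if they have the same $d$ and their ratio is a fourth power in $\BQ_v$ for every $v\in\Sigma_0$.
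Each class $\fX$ has positive density. Its \emph{index}
$$u:=\dim_{\BF_2}\Sel_\phi(E_D/\BQ)-\dim_{\BF_2}\Sel_\phi(E_{-4D}/\BQ)$$
does not depend on $D\in\fX$, by the local formula \eqref{index}. Put
$$r_k(D):=\dim_{\BF_2}2^{k-1}\big(\Sel_{2^\infty}(E_D/\BQ)[2^k]\big)\qquad(k\ge1).$$
These numbers determine the $2^\infty$-Selmer group, and $r_1$ is the $2$-Selmer rank modulo torsion.
Let $\eta_k=\prod_{i=1}^k(1-2^{-i})$ and $\eta'_k=\prod_{i=1}^k(1-4^{-i})$.
A uniformly random alternating $m\times m$ matrix over $\BF_2$ has corank $j$ with probability
$$P(j\mid m)=2^{-j(j-1)/2}\,\frac{\eta_m}{\eta_j\,\eta'_{(m-j)/2}}$$
if $0\le j\le m$ and $j\equiv m\bmod2$, and with probability $P(j\mid m)=0$ otherwise.

\s{\bf Theorem A}. {\em Let $\fX$ be a class of index $u$. For any $m_1,\dots,m_k\ge0$, the $D\in\fX$ with
$r_1(D)=m_1,\dots,r_k(D)=m_k$ have density
$$\pi_u(m_1)\prod_{i=1}^{k-1}P(m_{i+1}\mid m_i),\qquad\text{where}\qquad
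\pi_u(m):=\sum_{\substack{a,b\ge0\\a-b=u}}\frac{2^{-ab}\,\delta}{\eta_a\eta_b}\,P(m-a\mid b).$$}

Thus the departure from \cite{BKLPR} lies entirely in $r_1$.
Theorem A follows from the joint law for $E_D$ and $E_{-4D}$.
Let $A_j$ be $E_D$ for even $j$ and $E_{-4D}$ for odd $j$, with isogenies $\phi:A_{j+1}\to A_j$.
Put $S_j=\Sel_{2^\infty}(A_j/\BQ)$ and, for $s\ge1$,
$$R_s^j:=S_j[\phi]\cap\phi^{s-1}S_{j+s-1},\qquad a_s:=\dim_{\BF_2}R_s^0,\qquad b_s:=\dim_{\BF_2}R_s^1 .$$

\s{\bf Theorem B}. {\em Let $\fX$ be a class of index $u$. Every condition on finitely many of the pairs $(a_s,b_s)$
has a density in $\fX$, equal to its probability for the following Markov chain.
\begin{itemize}
\item[(1)] $(a_1,b_1)=(a,b)$ with probability $2^{-ab}\delta/(\eta_a\eta_b)$, for $a,b\ge0$ with $a-b=u$.
\item[(2)] For odd $s$, the numbers $a_{s+1}$ and $b_{s+1}$ are the coranks of independent uniformly random alternating matrices over $\BF_2$ of sizes $a_s$ and $b_s$.
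\item[(3)] For even $s$, both $a_s-a_{s+1}$ and $b_s-b_{s+1}$ equal the rank of one uniformly random $a_s\times b_s$ matrix over $\BF_2$.
\end{itemize}}

Part (1) is essentially the theorem of Kane and Thorne. We derive it in Proposition \ref{first}, along with finer information that is needed later.
Parts (2) and (3) are Proposition \ref{uniform}.
Known results on $L$-values turn Theorem A into the following statement.

\s{\bf Theorem C}. {\em Let $\fX$ be a class of index $u$.
\begin{itemize}
\item[(1)] If $u$ is even, the $D\in\fX$ such that $L(E_D,1)\ne0$ and the analytic Sha of $E_D$ is odd have density
$\delta/\eta'_{-u/2}$ when $u\le0$, and $0$ when $u>0$.
\item[(2)] For almost all $D\in\fX$, the corank of $\Sel_{2^\infty}(E_D/\BQ)$ is $0$ if $u$ is even and $1$ if $u$ is odd.
Among all fourth-power-free $D$, each of these coranks has density $1/2$.
\item[(3)] If $u$ is even, almost all $E_D$ with $D\in\fX$ have analytic rank $0$ and satisfy the full BSD conjecture.
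\end{itemize}}

Here are three examples, with $n$ positive and square-free. The indices are read off from \cite[X.6.2]{Sil}.
$$
\begin{array}{|c|c|c|c|}\hline
\text{curve}&n\bmod16&u&\text{density of odd analytic Sha}\\\hline
y^2=x^3+nx&7&0&\delta\\
y^2=x^3-4nx&1&-2&4\delta/3\\
y^2=x^3+nx&1&2&0\\\hline
\end{array}
$$
As $u\to-\infty$, the density in (1) tends to the value $0.419422\cdots$ of \cite{BKLPR}.
The preprints \cite{OA} announce the full BSD conjecture for every elliptic curve over $\BQ$ of $2^\infty$-Selmer corank at most one.
Granting this, (2) shows that almost all curves of $j$-invariant $1728$ satisfy BSD, and that half of them have analytic rank one.
Theorems A--C do not use \cite{OA}.

The idea of taking iterated differences over a grid of twists, so that only a Frobenius symbol survives, is Smith's \cite{Sm1}.
We apply it to a matrix of Fox derivatives, in the spirit of Morishita's description of class groups by arithmetic Milnor invariants \cite{Mor}.
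Its truncations compute all the pairings (Proposition \ref{matrix}).
The part of the matrix that depends on $k$ given primes has depth at least $k-2$ in the $(i-1)$-adic filtration (Lemma \ref{expansion}).
This does not require $i$ to be rational, and it holds on the whole grid.
Choosing the Frobenius words at random then reduces equidistribution to the Chebotarev theorem (Lemma \ref{box}).

\s{\bf Notations}. Densities are natural densities with respect to $|D|$. We fix a class $\fX$, and implied constants may depend on it.
For $D=dn\in\fX$ with $n>1$, let $\Omega$ be the set of primes dividing $n$, let $\Sigma=\Sigma_0\cup\Omega$, and let $D_j=(-1)^jD$.
The group $\BQ(\Sigma,2)\subset\BQ^\times/(\BQ^\times)^2$ is generated by $\Sigma$, with $\infty$ read as $-1$, and is identified with $\BF_2^\Sigma$.
We identify square classes with quadratic characters. Hilbert symbols $(x,y)_v$ take values in $\BF_2$. The symbol $\BE$ denotes an average.

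\section{Cassels--Tate pairings and Fox derivatives}

\subsection{The chain of isogenies}

Put $V=\BQ_2(i)$, $\varpi=i-1$ and $T_j=\varpi^j\BZ_2[i]$. We regard $V$ as a vector space over $\BQ_2$.
Fix a fourth root of $-1$, and take the positive fourth root of each prime.
This defines $m^{1/4}$ for every integer $m\ne0$, and a cocycle $\kappa_m(g)=g(m^{1/4})/m^{1/4}$.

Let $\zeta\in\mu_4$ act on $E_D$ by $(x,y)\mapsto(\zeta^2x,\zeta^3y)$, and identify the $2$-adic Tate module of $E_1$ with the $\BZ_2[i]$-module $T_1$.
The map $(x,y)\mapsto(D^{1/2}x,D^{3/4}y)$ identifies the Tate module of $E_D$ with $T_1$, with Galois action $\rho_D=\kappa_D\rho_1$.
This action is semilinear, so it preserves each $T_j$. Since $T_j/T_{j+1}=\BF_2$,
\begin{equation}\label{unipotent}
(\rho_D(g)-1)T_j\subset T_{j+1}.
\end{equation}
In particular $\rho_D$ has pro-$2$ image. It is unramified outside $\Sigma$.
We have $A_j[2^\infty]=V/T_{j+1}$, and $\phi$ is the natural projection.

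Let $\Sel^j\subset\BQ(\Sigma,2)$ be the Selmer group of $A_j[\phi]=T_j/T_{j+1}$, with local conditions $L_v^j$.
By descent via $2$-isogeny \cite[X.4.9]{Sil} it contains $D_j$, the class of a point of order two.
By local duality, $L_v^j$ and $L_v^{j+1}$ are exact annihilators for the Hilbert symbol.
For $p\in\Omega$ the class $D_j$ is not a local square, so
\begin{equation}\label{local}
L_p^j=\langle D_j\rangle=\{x:(x,-D_j)_p=0\}.
\end{equation}
The group $\BQ(\Sigma,2)$ is its own annihilator in $\bigoplus_{v\in\Sigma}\BQ_v^\times/(\BQ_v^\times)^2$, a space of dimension $2\#\Sigma$. Linear algebra gives
\begin{equation}\label{index}
u=\dim\Sel^0-\dim\Sel^1=\sum_{v\in\Sigma_0}(\dim L_v^0-1).
\end{equation}

Let $K_s^j\subset\Sel^j$ be the image of the Selmer group of $A_{j+s-1}[\phi^s]=T_j/T_{j+s}$.
Since $n>1$, each $A_j(\BQ)_{\rm tor}$ has order two \cite[X.6.1]{Sil}. So $\Sel^j\to S_j[\phi]$ is onto with kernel $\langle D_j\rangle$.
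The class $D_j$ is the reduction of the coboundary of a generator of $T_{j-1}$, which is $T_j$-valued by \eqref{unipotent}. Hence $D_j\in K_s^j$, and
$$R_s^j=K_s^j/\langle D_j\rangle .$$

Let $\langle\ ,\ \rangle$ denote the Cassels--Tate pairing on $S_j$. For $x\in R_s^j$ and $y\in R_s^{j+s-1}$,
choose $\xi\in S_{j+s-1}$ with $\phi^{s-1}\xi=x$, and put
$$B_s(x,y)=\langle\xi,y\rangle\in\tfrac12\BZ/\BZ=\BF_2 .$$
For odd $s$ this pairs each of $R_s^0,R_s^1$ with itself. For even $s$ it pairs them with each other.

\begin{lem}\label{pairing}
The pairing $B_s$ is well defined and symmetric, and it is alternating for odd $s$. Its kernel in $R_s^j$ is $R_{s+1}^j$.
\end{lem}

\begin{proof}
We use Lemma \ref{cassels}(i). Write $y=\phi^{s-1}\xi'$. Then $\langle\xi,y\rangle=\langle x,\xi'\rangle=-\langle\xi',x\rangle$,
which shows that $B_s$ is well defined and symmetric. If $s=2k+1$, then $B_s(x,x)=\langle\xi,2^k\xi\rangle=0$.
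Finally, $y$ is in the kernel exactly when it is orthogonal to $S_{j+s-1}[\phi^s]$.
The pairing is perfect modulo the maximal divisible subgroups, and $\phi$ is surjective on those subgroups.
So this happens exactly when $y$ is in the image of $\phi^s$.
\end{proof}

\subsection{A matrix for all higher descents}\label{s:matrix}

Let $X$ be at least every prime of $\Sigma$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $\BQ$
unramified outside $\infty$ and the primes up to $X$. For each of these places choose $\tau_v\in G$ as follows.
\begin{itemize}
\item $\tau_\infty$ is complex conjugation.
\item For odd $q$, the element $\tau_q$ generates an inertia group at $q$, and $\kappa_q(\tau_q)=i$.
\item $\tau_2$ moves $\sqrt2$, and fixes $i$ and $q^{1/4}$ for all odd $q$.
\end{itemize}
The last element exists by Kummer theory over $\BQ(i)$. Indeed, suppose $4=m\alpha^4$ with $m$ positive and odd and $\alpha\in\BQ(i)$.
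Valuations show that $m$ is a fourth power, so one of $\pm2$ is a square in $\BQ(i)$, which is false.

The $\tau_v$ are dual to the basis $-1,2,3,5,\dots$ of $H^1(G,\BF_2)$, so they generate $G$.
Let $F$ be the free pro-$2$ group on letters $\gamma_v$, and map it onto $G$ by $\gamma_v\mapsto\tau_v$. Our choices give
\begin{equation}\label{monodromy}
\rho_D(\tau_v)=i\ \ (v\in\Omega),\qquad\rho_D(\tau_v)=1\ \ (v\notin\Sigma),\qquad\rho_D(\tau_v)=\rho_d(\tau_v)\ \ (v\in\Sigma_0).
\end{equation}

Put $U=V^\Sigma$ and $U_j=T_j^\Sigma$. The \emph{leading term} of $w\in U_j$ is its image in $U_j/U_{j+1}=\BQ(\Sigma,2)$.
For $w\in U$, let $z_w:F\to V$ be the cocycle with $z_w(\gamma_v)=w_v$ for $v\in\Sigma$ and $z_w(\gamma_v)=0$ otherwise.
The ring $\BZ_2[[F]]$ consists of the non-commutative power series in $Y_v=\gamma_v-1$.
The Fox derivatives of $\omega\in F$ are defined by $\omega-1=\sum_v(\partial_v\omega)Y_v$, and
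$$z_w(\omega)=\sum_{v\in\Sigma}\rho_D(\partial_v\omega)\,w_v .$$

For $v\in\Sigma$, let $G_v$ be the maximal pro-$2$ quotient of the local Galois group, mapped to $G$ by a choice of place.
Choose minimal generators $g_{v,1},\dots,g_{v,k_v}$ of $G_v$, and words $\omega_{v,k}\in F$ with the same images in $G$.
For $p\in\Omega$ we take $\tau_p$ and a Frobenius element $\sigma_p$, with words $\gamma_p$ and $\omega_p$.

Let $\Lambda_v$ be the space of cocycles $G_v\to V$ whose class lies in the $\BQ_2$-span of the Kummer image of $E_D(\BQ_v)$.
For $v\ne2$ these are the coboundaries. Evaluation on the generators embeds $\Lambda_v$ in $V^{k_v}$.
A local cocycle with values in $T_j/T_t$ satisfies the Selmer condition exactly when it is the reduction modulo $T_t$ of an element of $\Lambda_v$. Define
$$M:U\longrightarrow U':=\bigoplus_{v\in\Sigma}V^{k_v}/\Lambda_v,\qquad w\longmapsto\big(z_w(\omega_{v,k})\big)_{v,k},$$
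and let $U'_j$ be the image of $\bigoplus_vT_j^{k_v}$. Then $MU_j\subset U'_j$, and
$$U'_t/U'_{t+1}=\bigoplus_{v\in\Sigma}H^1(\BQ_v,\BF_2)/L_v^t .$$
Each $y\in\Sel^{t-1}$ defines a functional $\lambda_y:(c_v)\mapsto\sum_v(c_v,y)_v$ on this quotient.

For $p\in\Omega$ we identify $V^2/\Lambda_p$ with $V$ by $(\alpha,\beta)\mapsto\beta-(\rho_D(\sigma_p)-1)\varpi^{-1}\alpha$.
By \eqref{unipotent}, the image of $T_j^2$ is $T_j$. The row of $M$ at $p$ becomes
\begin{equation}\label{row}
M_{pv}=\rho_D(\partial_v\omega_p)\quad(v\ne p),\qquad M_{pp}=\rho_D(\partial_p\omega_p)-\rho_D(\omega_p-1)\,\varpi^{-1}.
\end{equation}
On the corresponding summand $\BF_2$ of $U'_t/U'_{t+1}$, the functional $\lambda_y$ is multiplication by $\ord_p(y)$.

\begin{prop}\label{matrix}
Let $s\ge1$ and $t=j+s$.
\begin{itemize}
\item[(i)] $K_s^j$ is the set of leading terms of those $w\in U_j$ for which $Mw\in U'_t$.
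\item[(ii)] If such a $w$ has leading term $x$, then $B_s(x,y)=\lambda_y(Mw)$ for all $y\in K_s^{t-1}$.
\end{itemize}
\end{prop}

\begin{proof}
A Selmer cocycle with values in $T_j/T_t$ factors through $G$ and vanishes on $\tau_v$ for $v\notin\Sigma$.
Lifting its values on the other $\tau_v$ gives $w\in U_j$ with $Mw\in U'_t$.

Conversely, let $w\in U_j$ and $Mw\in U'_t$. For $v\in\Sigma$ choose $f_v\in\Lambda_v$ with $z_w(\omega_{v,k})\equiv f_v(g_{v,k})\bmod T_t$ for all $k$.
Each $f_v$ is $T_j$-valued. We claim that $z_w\bmod T_m$ factors through $G$ for $j\le m\le t+1$.

This is trivial for $m=j$. Suppose it holds for some $m\le t$.
The obstruction to lifting the resulting Galois cocycle to $T_j/T_{m+1}$ lies in $H^2(\BQ,\BF_2)=\mathrm{Br}(\BQ)[2]$.
It vanishes at $v\in\Sigma$, where $f_v$ gives a lift, and at $v\notin\Sigma$, where the cocycle is unramified. So a global lift exists.
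By adding a quadratic character we can make the lift unramified outside $\Sigma$.
By adding an element of $\BQ(\Sigma,2)$ we can then make its value at $\tau_v$ equal to $w_v$ for every $v\in\Sigma$.
It now agrees with $z_w\bmod T_{m+1}$ on generators, which proves the claim.

Hence $z_w\bmod T_t$ is a Selmer cocycle, and (i) follows. Let $\xi$ be its class in $\Sha(A_{t-1}/\BQ)$.
The cocycle $z_w\bmod T_{t+1}$ gives $\xi_1\in H^1(\BQ,A_t)$ with $\phi\xi_1=\xi$.
The class $\xi_1$ is locally trivial outside $\Sigma$. At $v\in\Sigma$ it is the image of $c_v=z_w-f_v\in H^1(\BQ_v,T_t/T_{t+1})$.
Since $(c_v)$ represents $Mw$ modulo $U'_{t+1}$, part (ii) follows from Lemma \ref{cassels}(ii).
\end{proof}

\section{$\phi$-Selmer groups and their density}

\subsection{Grids of twists}

We let $n\le X$ run over the positive square-free integers prime to $2d$. Put $\ell=\log\log X$.
Let $Q$ be $16$ times the product of the odd primes dividing $d$. Whether $dn\in\fX$ depends only on $n\bmod Q$.

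Put $Z=\exp(\ell^{10})$, and cut $(Z,\infty)$ into consecutive intervals $(y,(1+\ell^{-2})y]$. A \emph{grid} is a set
$$\{n_0q_1\cdots q_\nu:\ q_i\in\CP_i\},$$
where $\CP_1,\dots,\CP_\nu$ are the sets of primes in $\nu$ distinct intervals, and $n_0$ is square-free, prime to $2d$, with no prime factor above $Z$.
Distinct grids are disjoint. On a grid we identify $\Sigma$ with a fixed set, by labelling $q_i$ with $i$.

Let $y_i$ be the left end of the $i$-th interval. The index $i$ is called
\begin{itemize}
\item \emph{large} if $\log y_i\ge\ell^{30}$;
\item \emph{low} if it is large and $\log y_i\le(\log X)^{1/10}$;
\item \emph{high} if $\log y_i\ge(\log X)^{1/2}$.
\end{itemize}
Let $N\subset\Omega$ be the set of large indices. A grid is \emph{good} if
\begin{itemize}
\item[(a)] it lies in $[1,X]$, and $\nu\le2\ell$;
\item[(b)] $\#(\Omega\setminus N)\le\sqrt\ell$, and there are at least $\ell/20$ low and at least $\ell/20$ high indices;
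\item[(c)] $Qn_0$ is not divisible by the exceptional conductor for $\exp(\ell^{11})$ (Lemma \ref{analytic}(i)).
\end{itemize}

\begin{lem}\label{grids}
All but $o(X)$ of our integers $n\le X$ lie in a good grid.
\end{lem}

\begin{proof}
The sum of $1/p$ over one interval is $O(\ell^{-2})$. So $O(X/\ell)$ integers have two prime factors in the same interval.
The bounds on numbers of prime factors hold for almost all $n$ by the Tur\'an--Kubilius inequality.
A grid with $\nu\le2\ell$ that has elements on both sides of $X$ lies within $O(X/\ell)$ of $X$.
Finally, the exceptional conductor tends to infinity with $X$, so (c) removes $o(X)$ integers.
\end{proof}

From now on $n$ is uniformly distributed on a good grid. All estimates are uniform in the grid.

The \emph{table} of $n$ lists the residues modulo $Q$ of the primes of $\Omega$, and the symbols $(\frac pq)$ for $p<q$ in $\Omega$.
It determines whether $dn\in\fX$. If so, it determines the subspaces $\Sel^0,\Sel^1\subset\BF_2^\Sigma$,
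because the $L_v^j$ with $v\in\Sigma_0$ depend only on $\fX$.
Call an entry \emph{free} if it involves a large index.

\begin{lem}\label{model}
Up to an error $o(1)$ in total variation, the free entries are uniformly distributed, and independent of each other and of the remaining entries.
\end{lem}

\begin{proof}
There are $\exp(O(\ell^2))$ tables. By Fourier inversion it suffices to prove $\BE(\chi g)\ll\exp(-\ell^9)$
when $\chi$ is a non-trivial character of the free entries and $g$ is a function of the non-large primes with $|g|\le1$.

If $\chi$ involves some $(\frac{q_i}{q_j})$, fix the other primes and apply Lemma \ref{analytic}(ii).
The average is $\ll\ell^4(\log X)^2Z^{-1/32}$.
Otherwise $\chi=\prod_{i\in N}\chi_i(q_i)$, where the $\chi_i$ are Dirichlet characters modulo $Qn_0\le\exp(\ell^{11})$, not all principal.
Then (c) and Lemma \ref{analytic}(i) give the bound $O(\exp(-\ell^{14}))$.
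\end{proof}

\subsection{The first descent}

For a tuple $\bx=(x_1,\dots,x_k)$ in $\BQ(\Sigma,2)$ and $p\in\Omega$, put $\bx(p)=(\ord_px_i)_i\in\BF_2^k$.
Call $\bx$ \emph{independent} if the $\bx(p)$ with $p\in N$ span $\BF_2^k$ affinely.
Call it \emph{balanced} if every vector of $\BF_2^k$ equals $\bx(p)$ for at least $\sqrt\ell$ low indices and at least $\sqrt\ell$ high indices.
We say that $D$ is \emph{spread} if some bases of $\Sel^0/\langle D\rangle$ and $\Sel^1/\langle-D\rangle$ have lifts which together form a balanced tuple.

\begin{prop}\label{first}
Conditionally on $D=dn\in\fX$, the following hold.
\begin{itemize}
\item[(i)] For fixed $a,b\ge0$ with $a-b=u$, we have $(a_1,b_1)=(a,b)$ with probability $2^{-ab}\delta/(\eta_a\eta_b)+o(1)$.
\item[(ii)] $D$ is spread with probability $1-o(1)$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{model} we may take the free entries to be exactly uniform and independent, and fix the others.
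The Hilbert symbols computed from a table satisfy the product formula.
The event $dn\in\fX$ depends only on the residues and has probability bounded below, so conditioning on it preserves estimates of size $o(1)$.
We also note that, for $x\in\BQ(\Sigma,2)$ and $p,q\in\Omega$,
\begin{equation}\label{flip}
\text{changing the symbol at }\{p,q\}\text{ adds }\ord_px+\ord_qx\text{ to both }(x,-D_j)_p\text{ and }(x,-D_j)_q .
\end{equation}
The change has no effect at other places.

\emph{Step 1: independence.}
Let $\mathcal E$ be the event that some $x\ne1$ supported on $\Sigma\setminus N$ is a square modulo every prime of $N$.
It has probability at most $2^{O(\sqrt\ell)-\#N}$.
Outside $\mathcal E$, condition \eqref{local} shows that each $\Sel^j$ injects into $\BF_2^N$. The class $D_j$ maps to the vector $\mathbf1$ of ones.

Suppose that $x\in\Sel^0$ and $x'\in\Sel^1$ have the same non-constant image $w\in\BF_2^N$, of weight $h$.
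Then $y=xx'$ is supported on $\Sigma\setminus N$, and \eqref{local} shows that $(-1)^{w_q}y$ is a square modulo each $q\in N$.
One of $\pm y$ is non-trivial, so this has probability at most $2^{-\min(h,\#N-h)}$. It does not involve the symbols inside $N$.
By \eqref{flip} and the connectedness of a complete bipartite graph, those symbols give $(x,-D)_q=0$ for all $q\in N$ with probability at most $2^{1-\#N}$.
Summing over $x,x'$ gives $2^{O(\sqrt\ell)}(3/4)^{\#N}=o(1)$.
Hence, with probability $1-o(1)$, lifts of bases of the two groups $\Sel^j/\langle D_j\rangle$ together form an independent tuple.

\emph{Step 2: an upper bound.}
Fix $k$, parities $j_1,\dots,j_k$, an independent tuple $\bx$, and the residues.
Put $e_p=((x_i,-D_{j_i})_p)_i\in\BF_2^k$. By \eqref{flip}, the vector $e=(e_p)_{p\in\Omega}$ is uniform on a coset of the subspace whose annihilator is
$$\mathcal A=\big\{(\mu_p)_{p\in\Omega}:\ (\mu_p+\mu_q)\cdot(\bx(p)+\bx(q))=0\ \text{ for all }p\in\Omega,\ q\in N\big\}.$$
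If $\mu\in\mathcal A$ and $\bx(p)=\bx(p')$, then $\mu_p+\mu_{p'}$ is orthogonal to all $\bx(p)+\bx(q)$ with $q\in N$, and so is zero.
Thus $\mu_p$ is a function of $\bx(p)$, and $\#\mathcal A=O_k(1)$. Hence $e=0$ with probability $O_k(2^{-k\#\Omega})$.

Only $o(2^{k\#\Sigma})$ tuples are unbalanced. So the expected number of independent unbalanced tuples with $x_i\in\Sel^{j_i}$ for all $i$ is $o(1)$.

We can repeat the argument with $N$ in place of $\Omega$, fixing everything except the symbols inside $N$.
The conditional expectation of the number of independent tuples in $\Sel^0$ is then $2^{O_k(\sqrt\ell)}$.
So $\mathcal E$ contributes $o(1)$ to the expected number of such tuples.

\emph{Step 3: moments.}
Now let all $j_i=0$ and let $\bx$ be balanced. Write $\mu_p=\mu_0+f(\bx(p))$ with $f(0)=0$.
The equations of $\mathcal A$ say that $f(\alpha)\cdot\alpha=0$ and $f(\alpha)\cdot\beta=f(\beta)\cdot\alpha$ for all $\alpha,\beta\in\BF_2^k$.
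So $f$ is given by an alternating matrix, and $\#\mathcal A=2^{k+\binom k2}$.

Write $x_i$ as a unit times a power of $D$ in $\BQ_p$. This gives
$$(x_i,x_h)_p=\bx(p)_i\,e_{p,h}+\bx(p)_h\,e_{p,i}+(-1,p)_p\,\bx(p)_i\bx(p)_h .$$
By the product formula, $e$ is therefore orthogonal to $\mathcal A$ exactly when
\begin{equation}\label{compatible}
\sum_{v\in\Sigma_0}(x_i,-D)_v=0\quad\text{for all }i,\qquad
\sum_{v\in\Sigma_0}(x_i,x_h)_v=c_{ih}\quad\text{for all }i<h,
\end{equation}
where $c_{ih}$ is the sum of $\bx(p)_i\bx(p)_h$ over the primes $p\equiv3\bmod4$ of $\Omega$.
In that case $e=0$ with probability $2^{-k\#\Omega}\#\mathcal A$. Otherwise $e$ is never zero.

Let $W=\bigoplus_{v\in\Sigma_0}\BQ_v^\times/(\BQ_v^\times)^2$ and $L=\bigoplus_{v\in\Sigma_0}L_v^0$.
The remaining Selmer condition is that each $x_i$ has image in $L$. It implies the first equations in \eqref{compatible}, since $-D\in L^\perp$.

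With probability $1-o(1)$, every reduced residue modulo $Q$ occurs at least $\sqrt\ell$ times in $N$.
By Step 2, the other choices of residues contribute $o(1)$ to the expected number of tuples. Fix residues with this property.
For a uniformly random tuple $\bx$, we claim that its image in $W^k$ and the numbers $c_{ih}$ are jointly uniform, up to $o(1)$.
The mean of a character of these data is a product over $\Sigma$.
If the character involves some $c_{ih}$, each $p\equiv3\bmod4$ contributes the mean of $(-1)^g$ for a non-affine quadratic function $g$, which has size at most $1/2$.
Any other non-trivial character has mean zero, because $\BQ(\Sigma,2)\to W$ is onto. This proves the claim.

By \eqref{index}, the expected number of independent tuples in $\Sel^0$ is therefore
$$2^{k\#\Sigma}\cdot\Big(\frac{\#L}{\#W}\Big)^k2^{-\binom k2}\cdot2^{k+\binom k2-k\#\Omega}+o(1)=2^{k(u+1)}+o(1).$$
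Outside $\mathcal E$, the number of these tuples is $2^k$ times the number of injections $\BF_2^k\to R_1^0$.
So after discarding $\mathcal E$, the mean number of injections tends to $2^{ku}$.

These moments determine the limit law. In terms of Gaussian binomial coefficients,
$$\mathbf1_{a_1=a}=\sum_{i\ge0}(-1)^i2^{\binom i2}\binom{a+i}{a}_2\binom{a_1}{a+i}_2 .$$
The partial sums are alternately upper and lower bounds, and the limiting mean of the $i$-th term tends to zero as $i\to\infty$.
The kernel of a uniformly random map $\BF_2^{m+u}\to\BF_2^m$ has the same limiting moments as $m\to\infty$.
By the count of matrices of given rank, it has dimension $a$ with limiting probability $2^{-ab}\delta/(\eta_a\eta_b)$. This proves (i).

In particular $a_1+b_1$ is bounded in probability, so (ii) follows from Steps 1 and 2.
\end{proof}

\section{Higher pairings and joint distribution}

Fix $s\ge1$ and a good grid. Implied constants may now depend on $s$.

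\subsection{Dependence on the primes}

Fix the elements $g_{v,k}$ for $v\in\Sigma_0$. The \emph{colour} of a prime $q$ is the list of the values $\kappa_q(g_{v,k})$, $v\in\Sigma_0$.
There are $O(1)$ colours. The colours of $q_1,\dots,q_\nu$ determine whether $dn\in\fX$.
At each $v\in\Sigma_0$ they also determine $\Lambda_v$ and the square classes of the $q_i$.

Fix a list of colours that occurs with $dn\in\fX$. Use its spaces $\Lambda_v$ for $v\in\Sigma_0$, together with \eqref{row},
to define $M$ at every point of the grid. Thus $M$ is a function on $\prod\CP_i$ with values in a fixed space $\mathrm{Hom}(U,U')$.
At points with the given colours it is the matrix of \S\ref{s:matrix}.

Let $\Fil^m$ denote the maps that raise the filtration by at least $m$, either from $U$ to $U'$ or from $V$ to $V$.
For $f\in\BZ_2[[F]]$ and a set $J$ of indices, let $\varepsilon(f;q_J)\in\BF_2$ be the sum of the coefficients in $f$
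of the $(\#J)!$ monomials obtained by multiplying the $Y_{q_i}$, $i\in J$, in some order.

\begin{lem}\label{expansion}
We can write $M=\sum_{I\subset\{1,\dots,\nu\}}M_I$, where $M_I$ depends only on $(q_i)_{i\in I}$ and lies in $\Fil^{\max(0,\#I-2)}$.
If $\#I=s+2$, then modulo $\Fil^{s+1}$ the matrix $M_I$ vanishes outside $I\times I$, and for distinct $h,l\in I$ its $(h,l)$ entry is
$$\varepsilon\big(\partial_{q_l}\omega_{q_h};\,q_{I\setminus\{h,l\}}\big)\,\varpi^s .$$
\end{lem}

\begin{proof}
By \eqref{monodromy}, $\rho_D$ sends $Y_{q_i}$ to $\varpi$ and kills $Y_v$ for $v\notin\Sigma$.
It sends each other $Y_v$ to an element that is constant on the grid, and lies in $\Fil^1$ by \eqref{unipotent}.
Given $f\in\BZ_2[[F]]$, group its surviving monomials according to the set $J$ of those $i$ for which $Y_{q_i}$ occurs. This gives
$$\rho_D(f)=\sum_Jf_J,\qquad f_J\equiv\varepsilon(f;q_J)\,\varpi^{\#J}\bmod\Fil^{\#J+1},$$
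where $f_J$ depends only on $f$ and $(q_i)_{i\in J}$.

Apply this to every Fox derivative in $M$, and to the elements $\omega_p-1$ in \eqref{row}.
Assign each term to the set $I$ consisting of $J$ and those of its row and column that lie in $\{1,\dots,\nu\}$.
A term from a Fox derivative lies in $\Fil^{\#J}$ and has $\#I\le\#J+2$.
Equality holds exactly when its row and column are distinct indices outside $J$.
A term from $\rho_D(\omega_p-1)\varpi^{-1}$ is diagonal and lies in $\Fil^{\max(0,\#J-1)}$, since $\omega_p-1$ has no constant term.
It has $\#I\le\#J+1$, with equality only if its row lies in $I$. The assertions follow.
\end{proof}

\subsection{Random Frobenius words}

Proposition \ref{matrix} holds for all choices made in \S\ref{s:matrix}. We now make some of them at random, independently of $n$.
For each prime $Z<q\le X$, start from a fixed pair $(\tau_q,\sigma_q)$ and replace it by
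$$(g_q\tau_q^{\pm1}g_q^{-1},\ g_q\sigma_qg_q^{-1}).$$
Here the $g_q\in G$ are independent and Haar distributed, and the sign keeps $\kappa_q(\tau_q)=i$.
This fixes the map $F\to G$. Then choose the words $\omega_p$, and the words $\omega_{v,k}$ for $v\in\Sigma_0$, independently and uniformly in their fibres.
From now on $\BE$ includes these choices.

\begin{lem}\label{box}
Let $I=\{h,l\}\sqcup J$, where $h$ is high, $l$ and the elements of $J$ are low, and $\#J=s$.
For $i\in I$ let $f_i$ be a function of the point of the grid and the random choices, with $|f_i|\le1$, that does not depend on $q_i$. Then, for large $X$,
$$\Big|\,\BE\,(-1)^{\varepsilon(\partial_{q_l}\omega_{q_h};\,q_J)}\prod_{i\in I}f_i\,\Big|\le\exp(-\ell^8).$$
\end{lem}

\begin{proof}
Apply the Cauchy--Schwarz inequality once for each $i\in I$. This removes the $f_i$, and bounds the $2^{s+2}$-th power of the left side by
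\begin{equation}\label{gowers}
\BE\,\Big(\frac1{\#\CP_h}\sum_{q\in\CP_h}(-1)^{\Phi(\omega_q)}\Big)^2 .
\end{equation}
The outer average is over the random choices and over pairs $q_i,q_i'\in\CP_i$ for $i\in J\cup\{l\}$.
The function $\Phi(\omega)$ is the sum of $\varepsilon(\partial_{q_l}\omega;q_J)$ over the $2^{s+1}$ ways of selecting one prime from each pair.
Let $\Pi$ be the set of primes in these pairs.
At a cost $O(\exp(-\ell^9))$ we may assume that $q_i\ne q_i'$ for all $i$, and that no prime of $\Pi$ divides the exceptional conductor for $\exp((\log X)^{1/5})$.
Fix such pairs, and fix $g_q$ for $q\in\Pi$.

We first show that $(-1)^\Phi$ is a matrix coefficient. Let $H$ be the elementary abelian $2$-group with basis $(t_i)_{i\in J}$, and put $t_*=\prod t_i$.
Define a homomorphism
$$F\longrightarrow\BF_2[H]\rtimes H,\qquad\omega\longmapsto(c_\omega,t_\omega),$$
as follows. For $i\in J$, both $\gamma_{q_i}$ and $\gamma_{q_i'}$ map to $t_i\in H$.
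Both $\gamma_{q_l}$ and $\gamma_{q_l'}$ map to $1\in\BF_2[H]$. All other generators map to the identity.
Then $c_\omega$ is the image of $\partial_{q_l}\omega+\partial_{q_l'}\omega$ in $\BF_2[H]$.
This ring is commutative with $(t_i-1)^2=0$. So $\Phi(\omega)$ is the coefficient of $\prod_{i\in J}(t_i-1)$ when $c_\omega$ is expanded in the $t_i-1$.
That coefficient equals the coefficient $c_\omega(t_*)$ of the group element $t_*$.

Let $F$ act on $\BC[H]$ by
$$\theta(\omega)[t]=(-1)^{c_\omega(t_\omega t)}[t_\omega t].$$
The image contains all sign changes and all translations, so $\theta$ is irreducible of dimension $2^s\ge2$.
Moreover $(-1)^{\Phi(\omega)}$ is the coefficient of $[t_*]$ in $\theta(\omega)\sum_t[t]$.

Now ask whether $G$ has a representation $\Theta$ with $\Theta(\tau_v)=\theta(\gamma_v)$ for all $v$.
For $v\notin\Pi$ the condition reads $\Theta(\tau_v)=1$, which is unchanged when $\tau_v$ is conjugated or inverted.
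So neither the existence of $\Theta$ nor $\Theta$ itself depends on the remaining $g_q$.

Suppose $\Theta$ does not exist. Then $\theta$ is non-trivial on the normal subgroup $\ker(F\to G)$.
Being irreducible, it has no non-zero vector fixed by this subgroup. Hence $\theta$ averages to zero on every fibre of $F\to G$.
Given all the $g_q$, the signs $(-1)^{\Phi(\omega_q)}$ are independent with mean zero, and the mean square in \eqref{gowers} is $1/\#\CP_h$.

Suppose $\Theta$ exists. Then $\theta(\omega_q)=\Theta(\sigma_q)$ depends only on $g_q$, so the signs are again independent.
By Schur's lemma their means are $2^{-s}\operatorname{tr}\Theta(\sigma_q)$. The mean square is at most
$$\frac1{\#\CP_h}+\Big(\frac1{\#\CP_h}\sum_{q\in\CP_h}2^{-s}\operatorname{tr}\Theta(\sigma_q)\Big)^2 .$$
The field cut out by $\Theta$ has degree $O(1)$ and is unramified outside $\Pi\cup\{2,\infty\}$.
So the logarithm of its discriminant is $O((\log X)^{1/10})$.
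Each of its quadratic subfields is generated by the square root of a product of primes of $\Pi$, and so is not exceptional for $\exp((\log X)^{1/5})$.
Hence any zero $\beta$ in Lemma \ref{analytic}(iii) satisfies $1-\beta\gg(\log X)^{-1/5}$.
Since $\log y_h\ge(\log X)^{1/2}$ and $\operatorname{tr}\Theta$ has mean zero on $G$, that lemma bounds the last average by $O(\exp(-(\log X)^{1/5}))$.

So \eqref{gowers} is $O(\exp(-\ell^9))$, which suffices.
\end{proof}

\subsection{Equidistribution of the pairings}

A \emph{datum} consists of a list of colours with $dn\in\fX$ and a value of $M$ modulo $\Fil^s$. There are $\exp(O(\ell^2))$ data.
By Proposition \ref{matrix}(i), a datum determines the subspaces $K_1^j,\dots,K_s^j$ of $\BF_2^\Sigma$.
It therefore determines $(a_i,b_i)$ for $i\le s$, and whether $D$ is spread. Through the colours it also determines the functionals $\lambda_y$.

For each spread datum, choose lifts of bases of $R_s^0$ and $R_s^1$, and list them together as $\bx=(x_1,\dots,x_k)$.
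The vectors $\bx(p)$ are the images of those of a balanced tuple under a surjective affine map, so $\bx$ is balanced.
Let $\Delta$ be the set of pairs $\alpha<\beta$ for which $B_s(x_\alpha,x_\beta)$ is defined.
By Lemma \ref{pairing}, these entries determine $B_s$.

\begin{prop}\label{uniform}
For every spread datum and every non-empty $\Gamma\subset\Delta$, we have, for large $X$,
$$\Big|\,\BE\,\mathbf1_{\rm datum}\prod_{(\alpha,\beta)\in\Gamma}(-1)^{B_s(x_\alpha,x_\beta)}\Big|\le\exp(-\ell^8).$$
\end{prop}

\begin{proof}
Let $(\alpha,\beta)\in\Gamma$, with $x_\alpha\in K_s^j$, and put $t=j+s$.
Choose $w_\alpha\in U_j$ with leading term $x_\alpha$ such that $Mw_\alpha\in U'_t$.
This condition depends only on $M$ modulo $\Fil^s$, so one choice serves for the whole datum.
Extend $(-1)^{\lambda_{x_\beta}}$ from $U'_t/U'_{t+1}$ to a character $\psi_{\alpha\beta}$ of the finite group $U'_j/U'_{t+1}$. Then
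$$\psi(C)=\prod_{(\alpha,\beta)\in\Gamma}\psi_{\alpha\beta}(Cw_\alpha)$$
is a character of $\Fil^0/\Fil^{s+1}$. By Proposition \ref{matrix}(ii), the product in the statement equals $\psi(M)$ on the datum.

The indicator of the datum is a product of indicators of colours, times an average of terms $\overline{\chi(M_0)}\chi(M)$.
Here $M_0$ is the given value of $M$, and $\chi$ runs over the characters of $\Fil^0/\Fil^s$.
So it suffices to bound the mean of $(\psi\chi)(M)$ times the indicators of colours.

Pick one $(\alpha,\beta)\in\Gamma$. Since $\bx$ is balanced, we can choose
\begin{itemize}
\item a high index $h$ such that $\bx(h)$ is the $\beta$-th unit vector;
\item a low index $l$ such that $\bx(l)$ is the $\alpha$-th unit vector;
\item a set $J$ of $s$ low indices on which $\bx$ vanishes.
\end{itemize}
Put $I=\{h,l\}\cup J$, and use Lemma \ref{expansion} to write $(\psi\chi)(M)=\prod_{I'}(\psi\chi)(M_{I'})$.
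The factors with $\#I'>s+2$ equal $1$. Every remaining factor with $I'\ne I$ is independent of some $q_i$ with $i\in I$.
The same is true of each indicator of a colour.

For $I'=I$ we have $M_I\in\Fil^s$, so $\chi(M_I)=1$. Modulo $\Fil^{s+1}$, the matrix $M_I$ is supported on $I\times I$.
So the contribution of $(\alpha',\beta')\in\Gamma$ to $\psi(M_I)$ is bilinear in the restrictions of $x_{\alpha'}$ and $x_{\beta'}$ to $I$.
Only $x_\alpha$ and $x_\beta$ have non-zero restrictions. Since $\alpha'<\beta'$, only $(\alpha,\beta)$ contributes, and it selects the $(h,l)$ entry. Thus
$$\psi(M_I)=(-1)^{\varepsilon(\partial_{q_l}\omega_{q_h};\,q_J)},$$
and Lemma \ref{box} completes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{grids} it suffices to work on a good grid. Part (1) is Proposition \ref{first}(i).

Apply Fourier inversion to Proposition \ref{uniform}, and sum over the $\exp(O(\ell^2))$ spread data and values of $B_s$.
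The other data have total probability $o(1)$ by Proposition \ref{first}(ii).
So, up to a total error $o(1)$, the entries of $B_s$ indexed by $\Delta$ are uniform and independent, given $(a_i,b_i)_{i\le s}$.
For odd $s$ they form two alternating matrices, of sizes $a_s$ and $b_s$. For even $s$ they form one $a_s\times b_s$ matrix.
By Lemma \ref{pairing} the kernels have dimensions $a_{s+1}$ and $b_{s+1}$.
These dimensions do not depend on the random choices, so induction on $s$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem A]
The map $\phi$ sends $S_0[2]\cap2^{k-1}S_0$ onto $R_{2k}^1$ with kernel $R_{2k-1}^0$. Hence
$$r_k=a_{2k-1}+b_{2k}.$$
For $k=1$, Theorem B gives the law $\pi_u$.

Now reveal the chain up to $(a_{2k-1},b_{2k-1})$, and then reveal $b_{2k}$ but not $a_{2k}$. This determines $r_1,\dots,r_k$.
Take a uniformly random alternating matrix
$$\begin{pmatrix}C_1&C_2\\C_2^{\rm T}&C_3\end{pmatrix}$$
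over $\BF_2$, with diagonal blocks of sizes $a_{2k-1}$ and $b_{2k}$. Its corank can be computed in three steps, which have the same laws as the next transitions of the chain.

First split off a maximal non-degenerate block of $C_1$.
This leaves a matrix of the same shape, with $C_1=0$ of size $a_{2k}$, and with $C_2,C_3$ uniform and independent.
Next change bases so that $C_2$ is an identity matrix bordered by zeros, and split off the corresponding non-degenerate block.
This leaves the direct sum of a zero matrix of size $a_{2k+1}$ and a uniform alternating matrix of size $b_{2k+1}$.
Finally, the latter has corank $b_{2k+2}$.

So the conditional law of $r_{k+1}=a_{2k+1}+b_{2k+2}$ is $P(\,\cdot\mid r_k)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma \ref{bsd}(ii), the condition in (1) is equivalent to $r_1=0$.
We have $\pi_u(0)=0$ for $u>0$, and $\pi_u(0)=\delta P(0\mid-u)/\eta_{-u}=\delta/\eta'_{-u/2}$ for even $u\le0$. This proves (1).

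The corank of $S_0$ is the limit of the non-increasing sequence $r_k$, and $r_k\equiv u\bmod2$ by Lemma \ref{pairing}.
From any state $m\ge2$, the chain in Theorem A moves down with probability at least $1/2$.
So the density of $r_k\ge2$ tends to zero as $k\to\infty$. This proves the first assertion of (2), and (3) follows from Lemma \ref{bsd}(ii).

The sum of $1/|d|$ over all possible $d$ converges. So finitely many classes cover all fourth-power-free integers
outside a set of arbitrarily small upper density. Hence almost all $D$ have corank at most one, and it remains to see that the root number is equidistributed.
Fix $|d|$ and write $D=|d|m$. By Lemma \ref{bsd}(i), the root number is $\operatorname{sgn}(m)$ times a function of $m\bmod16$.
In each odd residue class modulo $16$, the positive and the negative square-free $m$ prime to $d$ have the same density. This completes the proof.
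\end{proof}

\appendix

\section{Some basic facts}

We state here the quoted results. The first is due to Cassels \cite{Ca}; see also \cite{Fi}.

\begin{lem}\label{cassels}
Let $\phi:A'\to A$ be an isogeny of elliptic curves over $\BQ$, with dual $\hat\phi$.
\begin{itemize}
\item[(i)] The Cassels--Tate pairing on $\Sha(A/\BQ)$ is alternating, and its kernel is the maximal divisible subgroup. The maps $\phi$ and $\hat\phi$ are adjoint.
\item[(ii)] Let $\xi_1\in H^1(\BQ,A')$ satisfy $\phi\xi_1\in\Sha(A/\BQ)$, and let $c_v\in H^1(\BQ_v,A'[\phi])$ map to the localization of $\xi_1$.
Then, up to a universal sign, $\langle\phi\xi_1,y\rangle=\sum_v\operatorname{inv}_v(c_v\cup y)$ for all $y\in\Sel_{\hat\phi}(A/\BQ)$.
\end{itemize}
\end{lem}

\begin{lem}\label{analytic}
There is an absolute constant $c>0$ such that the following hold.
\begin{itemize}
\item[(i)] \textup{(\cite[Chapters 14 and 20]{Da})}
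For $R\ge3$, at most one primitive character of conductor at most $R$ has an $L$-function with a real zero $\beta>1-c/\log R$.
Its conductor is called \emph{exceptional for $R$}; when it exists, it tends to infinity with $R$.
If $\chi$ is non-principal, of modulus at most $R\le\exp(\sqrt{\log x})$, and its conductor is not exceptional, then
$\sum_{p\le x}\chi(p)\ll x\exp(-c\sqrt{\log x})$.
\item[(ii)] \textup{(\cite[I, Lemma 4]{HB})}
If $|\alpha_p|,|\beta_q|\le1$, and $p,q$ run over odd primes, then
$$\sum_{x<p\le2x}\ \sum_{y<q\le2y}\alpha_p\beta_q\Big(\frac pq\Big)\ll xy\min(x,y)^{-1/32}.$$
\item[(iii)] \textup{(\cite[Theorem 1.3]{LO}, \cite{St})}
Let $K/\BQ$ be Galois of degree $m>1$ and absolute discriminant $d_K$, and let $C$ be a conjugacy class.
For $\log x\ge10m(\log d_K)^2$, the number of unramified $p\le x$ with Frobenius class $C$ is
$$\frac{\#C}{m}\operatorname{Li}(x)+O\Big(x^\beta+x\exp\big(-c\sqrt{(\log x)/m}\big)\Big).$$
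The term $x^\beta$ occurs only if $\zeta_K$ has a real zero $\beta\ge1-1/(4\log d_K)$.
Such a zero is simple, and is a zero of the zeta function of a quadratic subfield of $K$.
\end{itemize}
\end{lem}

\begin{lem}\label{bsd}
Let $D$ be fourth-power-free.
\begin{itemize}
\item[(i)] \textup{(\cite{Mon}, \cite{BS})}
The corank of $\Sel_{2^\infty}(E_D/\BQ)$ is even exactly when the root number is $+1$. If $4\nmid D$, the root number is
$$\operatorname{sgn}(-D)\,w_2(D)\prod_{p\ {\rm odd},\ p^2\|D}\Big(\frac{-1}p\Big),$$
where $w_2(D)=\pm1$ depends only on $D\bmod16$. If $4\mid D$, then $E_D$ is isogenous to $E_{-D/4}$.
\item[(ii)] \textup{(\cite{BT}, \cite{BF})}
If $\Sel_{2^\infty}(E_D/\BQ)$ is finite, then $L(E_D,1)\ne0$.
If $L(E_D,1)\ne0$, then $E_D(\BQ)$ and $\Sha(E_D/\BQ)$ are finite and the BSD formula holds.
\end{itemize}
\end{lem}

\end{document}
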